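# Collapses and Revivals of a Finite-Amplitude Breathing Mode in the Full Many-Body Dynamics of a Trapped Bose Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Collapses and revivals of the breathing mode of $N$ bosons in a spherical parabolic trap are derived from the $N$-body Schrödinger equation in the mean field scaling. All levels and all exchange terms are kept. The amplitude is independent of $N$, so the mode holds a macroscopic number of quanta. For small amplitudes and most couplings, we obtain the reduced density matrices in closed form for all times $t=o(N^{3/2})$. Mean field theory fails at $t\sim\sqrt N$, and the oscillation returns at multiples of a time proportional to $N$. For a weak, short-range interaction both times are about 8.5 times longer than in the two-level approximation.

---

Collective oscillations were among the first dynamical effects measured in trapped condensates [1], and mean field (MF) theory accounts well for their frequencies [2]. An oscillation that can be imaged has an energy proportional to the particle number $N$. Its quantum evolution therefore involves highly excited states of the many-body Hamiltonian.

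Kuklov, Chencinski, Levine, Schreiber and Birman [3] predicted that such an oscillation collapses and later revives. They allowed the atoms two orbitals and, in their analytical solution, dropped the exchange terms. Pitaevskii [4] and Dalfovo, Minniti and Pitaevskii [5] expressed the two times through the classical nonlinear frequency shift, treating the mode as an isolated anharmonic oscillator. Dephasing by fluctuations of the atom number was studied in Ref. [6]. The theory of revivals for one degree of freedom is well established [7]. It has remained an assumption that one mode of the gas stays isolated from infinitely many others for a time of order $N$.

In this paper we prove that this happens for the breathing mode at fixed amplitude, and we find the whole signal. General rigorous results on MF dynamics reach times of order $\ln N$ [8]. Longer times have been reached for dispersing gases [9] and for a few excitations of a stationary condensate [10], and the low-lying spectrum is known to all orders in $1/N$ [11]. To our knowledge, no earlier result follows a macroscopic collective oscillation of the untruncated trapped gas to its revival.

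The obstacle is that a mode of fixed amplitude has harmonics of every order, and these come arbitrarily close to resonance with the other modes. We control them by a Kolmogorov–Arnold–Moser (KAM) iteration. Its scheme is that of Ref. [12], and harmonic traps have been treated in other settings in Ref. [13]. We then build approximate eigenstates by integrating squeezed coherent states along the resulting orbit, an idea due in Fock space to Maslov and Shvedov [14]. The construction has to be carried to an energy error $o(1/N)$.

In oscillator units the Hamiltonian is

$$H_N=\sum_{i=1}^N h_i+\frac{\lambda}{N}\sum_{i<j}w(\mathbf x_i-\mathbf x_j),\qquad h=\tfrac12(-\nabla^2+\mathbf x^2-3),\tag{1}$$

where $\mathbf x\in\mathbb R^3$ and $w$ is a Gaussian of range $b$, with $\hat w(\mathbf q)=e^{-b^2q^2/2}$. The MF equation is $i\dot\phi=\delta\mathcal E/\delta\phi^*$, where $\mathcal E=\langle\phi,h\phi\rangle+\frac\lambda2\int|\phi|^2\,w*|\phi|^2$. A breathing solution of amplitude $\epsilon$ has the form

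$$\phi=e^{-i\mu t}\varphi(\omega t),\qquad \|\varphi\|=1,\qquad \overline{\mathrm{Re}\langle\varphi,i\varphi'\rangle}=\epsilon^2 .\tag{2}$$

Here $\varphi(\theta)$ is $2\pi$-periodic and the bar is the average over $\theta$. It corresponds to $N\epsilon^2$ quanta. We write $|\varphi^{\otimes r}\rangle\langle\varphi^{\otimes r}|=\sum_k\rho_k^{(r)}e^{-ik\theta}$.

Our result is as follows. *Let $b>0$ lie outside a certain countable set, and fix $\lambda_1,\delta>0$. For every sufficiently small $\epsilon>0$, and all $\lambda\in(0,\lambda_1)$ outside an $\epsilon$-dependent set of measure at most $\delta$, there are a solution (2) and real numbers $\chi\ne0$, $\kappa$, $\beta$ with the following property. Start the gas in the Bogoliubov state (24), which is condensed in $\varphi(0)$, with a Gaussian distribution of the number of quanta of variance $N\sigma^2$, $\sigma>0$. Then, as $N\to\infty$, each normalized $r$-particle density matrix satisfies*

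$$\rho^{(r)}(t)=\sum_k m_k(t)\,\rho_k^{(r)}+o(1)\tag{3}$$

*in trace norm, uniformly for $|t|\le t_N$ whenever $t_N=o(N^{3/2})$. With $Z_k=1+ik\kappa\sigma^2t/N$,*

$$m_k(t)=\frac{e^{-ik(\omega+\beta/N)t}}{\sqrt{Z_k}}\sum_{l\in\mathbb Z}e^{2\pi il(N\epsilon^2-k/2)}\exp\left[-\frac{\sigma^2(k\chi t-2\pi lN)^2}{2NZ_k}\right].\tag{4}$$

The coupling need not be weak. The classical coefficients $\chi,\kappa$ are given by Eqs. (17)–(19), and the quantum shift $\beta$ by Eq. (30). Uncorrelated initial states are treated after the proof.

We begin with the linear modes. The positive minimizer $\phi_0$ of $\mathcal E$ is unique, radial and of Schwartz class. By the implicit function theorem it is analytic in $\lambda\ge0$. On $\phi_0^\perp$ let $D=h+\lambda w*\phi_0^2-\mu_0>0$, where $\mu_0$ is the chemical potential. Let $K_{\rm ex}\ge0$ be the compression to $\phi_0^\perp$ of the kernel $\lambda\phi_0(\mathbf x)w(\mathbf x-\mathbf x')\phi_0(\mathbf x')$. As in Ref. [15], put

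$$\Omega=[D^{1/2}(D+2K_{\rm ex})D^{1/2}]^{1/2},\qquad u=D^{1/2}\Omega^{-1/2}\,\mathrm{Re}\,v+iD^{-1/2}\Omega^{1/2}\,\mathrm{Im}\,v .$$

Since $\Omega^2-D^2$ is Hilbert–Schmidt (HS), the resolvent formula for fractional powers shows that $\Omega-D$ and $D^{\pm1/2}\Omega^{\mp1/2}-1$ are HS and analytic in $\lambda$. The substitution $\phi=e^{-i\alpha}[(1+y_0-\|u\|^2)^{1/2}\phi_0+u]$ is canonical and gives

$$\mathcal E=\mathcal E(\phi_0)+\mu_0y_0+\langle v,\Omega v\rangle+G(y_0,v).\tag{5}$$

The remainder $G=O(\|v\|^3+|y_0|\|v\|+y_0^2)$ is analytic near the origin in the $L^2$ norm. Let $G_3,G_4$ be the cubic and quartic parts of $G(0,v)$.

The eigenvalues and eigenvectors of $\Omega$ continue analytically from $\lambda=0$ to all $\lambda\ge0$ [16]. Let $\psi_0,\psi_1,\psi_2$ be the lowest radial eigenfunctions of $h$. The breathing mode $(\omega_0,\psi)$ continues $(2,\psi_1)$, and we call the other eigenvalues $\nu_j$. With $v_1=e^{-i\theta}\psi$, define

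$$\frac{\delta G_3}{\delta v^*}(v_1)=\sum_{k=0,\pm2}g_ke^{-ik\theta},\qquad \chi_0=2\,\overline{G_4(v_1)}+2\sum_{k=0,\pm2}\langle g_k,(k\omega_0-\Omega)^{-1}g_k\rangle .\tag{6}$$

We shall need, for all $k\ge1$ and $1\le m\le6$,

$$k\omega_0\notin\mathbb Z,\quad k\omega_0\ne\nu_i-\nu_j,\quad k\omega_0\ne\nu_{j_1}+\dots+\nu_{j_m},\quad \partial_\lambda\omega_0\ne0,\quad\chi_0\ne0 .\tag{7}$$

These are countably many conditions on functions meromorphic in $\lambda$. They hold for all but countably many $\lambda$ unless one of them fails identically, and this can be excluded at first order in $\lambda$.

For an oscillator level with energy $E\ge1$ and angular momentum $\ell$, normal ordering of $e^{i\mathbf q\cdot\mathbf x}$ gives the direct and exchange shifts

$$\partial_\lambda\nu\big|_{\lambda=0}=\int\frac{d\mathbf q}{(2\pi)^3}e^{-(1+b^2)s}\Delta_{E\ell}(s),\qquad \Delta_{E\ell}=\sum_{n=1}^E\frac{M_n(-s)^n}{n!^2}+\frac{M_Es^E}{E!^2}.$$

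Here $s=q^2/2$, and $M_n>0$ is the mean of $a^{\dagger n}a^n$ for the oscillator along $\mathbf q$, averaged over directions. From $M_1=E/3$ and $M_2=[3E^2-E-\ell(\ell+1)]/15$ we get

$$\Delta_{11}=0,\quad\Delta_{20}=-\tfrac{2s}3+\tfrac{s^2}3,\quad\Delta_{22}=-\tfrac{2s}3+\tfrac{2s^2}{15},\quad\Delta_{31}=-s+\tfrac{11s^2}{30},\quad\Delta_{33}=-s+\tfrac{s^2}5 .$$

The integral of $s^n$ is a positive multiple of $(1+b^2)^{-n-3/2}$. Outside a countable set of $b$, an integer relation between shifts therefore implies the same relation between the polynomials. In particular $\omega_0$ is not constant, which settles the first and fourth conditions.

A sum resonance would require $2k=\sum E$ and $k\Delta_{20}=\sum\Delta_{E\ell}$. The coefficient of $s^3$ is negative for $E\ge4$ and zero otherwise, so all $E\le3$. The coefficient of $s^2$ is $E/6$ for the breathing mode and less than $E/6$ for the other four levels, which is a contradiction.

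A difference resonance would require $E_i=E_j+2k$. The term $s^{E_i-1}$ of $\Delta_i$ cannot be cancelled by $\Delta_j$, so $E_i=3$ and $E_j=k=1$. The list excludes this case too.

It remains to check $\chi_0$. Since $G=O(\lambda)$, the sum in Eq. (6) contributes at first order only through the level $\psi_2$, which is nearly resonant with $2\omega_0$. With $W_{ijkl}$ the symmetrized matrix elements of $w$ between the $\psi_n$,

$$\frac{\chi_0}\lambda=W_{0000}-4W_{0101}+W_{1111}+\frac{2W_{0211}^2}{4W_{0101}-2W_{0202}-W_{0000}}+O(\lambda).\tag{8}$$

Divided by $W_{0000}$, the leading term is a rational function of $b^2$. At $b=0$, Gaussian integration gives $W_{0101}=\frac58$, $W_{1111}=\frac{41}{64}$, $W_{0202}=\frac{63}{128}$ and $W_{0211}^2=\frac{4805}{24576}$ in units of $W_{0000}$. The rational function then equals

$$-\frac{55}{64}+\frac{4805}{6336}=-\frac{10}{99},\tag{9}$$

so it has finitely many zeros. Thus, for $b$ outside a countable set, conditions (7) hold for almost every $\lambda$. Finitely many short intervals around such points $\lambda_*$ cover $(0,\lambda_1)$ up to measure $\delta/2$, and it suffices to work in one of them.

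We next introduce a class of operators that the iteration will preserve. Let $\Pi_n$ project on the level $h=n$, let $\|\cdot\|_{64}$ be the Schatten norm, and set

$$[F]=\Big(\sum_n\|F\Pi_n\|_{64}^{64}\Big)^{1/64},\qquad |c+F|=|c|+\|F\|+[F]+[F^\dagger],\quad c\in\mathbb C .$$

Because $[F'F]\le\|F'\|[F]$, this norm defines a Banach algebra $\mathfrak A$. It contains all HS operators. It also contains multiplication by any $V\in L^{10}\cap L^\infty$, in particular by the convolution of $w$ with an integrable density. Indeed, the Koch–Tataru bound $\|\Pi_n\|_{L^2\to L^{5/2}}\le Cn^{-1/20}$ [17], Hölder's inequality and $\mathrm{rank}\,\Pi_n\le Cn^2$ give $\|V\Pi_n\|_{64}^{64}\le Cn^{-6/5}$ for $n\ge1$.

Let $A=h+c+B$ be self-adjoint, with $B$ bounded and $[B]<\infty$. Duhamel's formula gives $[Fe^{-itA}]\le[F]+|t|\,\|F\|[B]$, and hence

$$|e^{itA}Fe^{-itA}|\le C(1+|t|)|F| .\tag{10}$$

Applied over one trap period, it also gives

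$$\|(e^{-2\pi i(A-c)}-1)z\|^2\le2\pi\int_0^{2\pi}\|Be^{-ith}z\|^2dt=4\pi^2\sum_n\|B\Pi_nz\|^2 .$$

Thus $\sin^2\pi(A-c)\le\pi^2\sum_n\Pi_nB^2\Pi_n$. By the min–max principle the eigenvalues of $A$, again called $\nu_j$, obey

$$\sum_j\mathrm{dist}(\nu_j-c,\mathbb Z)^{64}\le C[B]^{64}.\tag{11}$$

We now construct the orbit. A unitary that differs from the identity by finite rank, and is smooth in $\lambda$, identifies $\{\phi_0,\psi\}^\perp$ with the fixed space $\mathfrak k=\{\psi_0,\psi_1\}^\perp$. Write $v=(\epsilon^2+y_1)^{1/2}e^{-i\theta}\psi+z$ with $z\in\mathfrak k$. Measure $y=(y_0,y_1)$ and the energy in units of $\epsilon^2$, and $z$ in units of $\epsilon$. Up to a constant, Eq. (5) becomes

$$K_0+R,\qquad K_0=\mu y_0+\omega y_1+\langle z,Az\rangle,\qquad A-h\in\mathfrak A,\tag{12}$$

where initially $\mu=\mu_0$ and $\omega=\omega_0$. Nothing depends on $\alpha$.

Consider functions analytic on $|\mathrm{Im}\,\theta|,|y|,\|z\|,\|z^*\|<\varsigma$. Their norm is the supremum of the modulus, of the $\mathfrak A$ norm of the mixed second derivative in $z,z^*$, and of the HS norms of the unmixed ones, plus the corresponding Lipschitz constants in $\lambda$. The second derivatives of $G$ consist of constants, potentials of the above form and HS kernels, and the unmixed ones contain only HS kernels. Therefore $\|R\|\le C\epsilon$ for $\varsigma=1/2$.

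Give $y$ degree two and $z,z^*$ degree one. Let $R^T$ be the Taylor part of $R$ of degree at most two. One step of the iteration solves

$$\{K_0,X\}=\Xi\equiv\hat K-R^T-\{R-R^T,X\}^T\tag{13}$$

for $X=X^T$. Here $\hat K$ absorbs the $\theta$-averages of the terms of type $1$, $y$ and $z^*z$, and is added to $K_0$. The last bracket raises the degree, so Eq. (13) is solved successively in degrees 0, 1 and 2.

On the $k$th harmonic one must invert an operator $\mathcal L$ equal to $k\omega$, $k\omega\pm A$, $k\omega\pm(A\otimes1+1\otimes A)$ or $k\omega+[A,\cdot\,]$. For $k=0$ only the middle two occur, and they are invertible because $A>0$. For $k\neq0$ we require

$$|k\omega-\nu_i+\nu_j|\ge\delta_k,\qquad|k\omega-\nu_{j_1}-\dots-\nu_{j_m}|\ge\delta_k\quad(m\le6),\qquad\delta_k=\gamma|k|^{-\tau}.\tag{14}$$

Choose a smooth, real, odd function $\Theta$ with $\Theta(x)=1/x$ for $|x|\ge1$. Its Fourier transform is bounded and decays rapidly. Following Ref. [18], we use

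$$\delta_k^{-1}\Theta(\mathcal L/\delta_k)=\delta_k^{-1}\int\hat\Theta(t)\,e^{it\mathcal L/\delta_k}dt$$

in place of $\mathcal L^{-1}$. This operator is defined for every $\lambda$, and it equals $\mathcal L^{-1}$ when (14) holds. By Eq. (10) and Duhamel's formula, its norm and its Lipschitz constant in $\lambda$ are at most $C(|k|/\gamma)^C$. Reducing $\varsigma$ by $d$ and using Cauchy estimates, we obtain $\|X\|+\|\hat K\|\le C(\gamma d)^{-C}\|R^T\|$ as long as $\|R\|\le1$.

Under the flow $\Phi^t$ of $X$, the angle $\theta$ moves independently of $y$ and $z$. The new $z$ is affine in $z,z^*$, and the new $y$ is affine in $y$ and quadratic in $z,z^*$, with coefficients in the same operator classes as $X$. For small $X$ the chain rule therefore bounds composition with $\Phi^t$, and the bracket with $X$, at the cost of factors $d^{-C}$. Define

$$R_+=R\circ\Phi^1+\int_0^1\Xi\circ\Phi^t\,dt-\hat K .$$

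When (14) holds, $(K_0+R)\circ\Phi^1=K_0+\hat K+R_+$. For every $\lambda$, up to terms quadratic in $\|R^T\|$, we have $R_+=R-R^T+\{R-R^T,X\}-\{R-R^T,X\}^T$, which has no part of degree at most two. Hence

$$\|R_+^T\|\le C(\gamma d)^{-C}\|R^T\|^2,\qquad\|R_+-R\|\le C(\gamma d)^{-C}\|R^T\| .\tag{15}$$

At step $n$ take $d=2^{-n-3}$ and replace $\gamma$ by $2^{-n}\gamma$. For $\epsilon<\epsilon_0(\gamma)$, Eq. (15) gives convergence on the whole $\lambda$ interval, with $R^T=0$ in the limit. The total changes of $\mu$, $\omega$, $A$ and the coordinates are $O(\epsilon)$, Lipschitz constants included.

If (14) holds at a given step, Eq. (13) shows that $\Phi^t$ preserves the domain of $A$. It conjugates the old and new Hamiltonian flows there, and so everywhere by continuity. If (14) holds at all steps, the conjugacy passes to the limit, because $A-h$ converges in norm.

Let us estimate the set of $\lambda$ on which (14) fails. The ordered eigenvalues $\nu_j$ and the constant $c$ are uniformly Lipschitz in $\lambda$, while the slope of $\omega$ stays away from zero. There is thus a $k_0$ such that, for $|k|>k_0$, the divisors in (14) and the functions $k\omega\pm(\nu_j-c)$ are monotone with slopes of order $|k|$.

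For $|k|\le k_0$ the unperturbed divisors at $\lambda_*$ are bounded away from zero by (7), since by (11) the differences $\nu_i-\nu_j$ accumulate only at integers. They remain so on a short enough interval for small $\epsilon$.

For $|k|>k_0$, only $O(|k|^{18})$ sums can violate (14), and each does so on a set of measure $O(\delta_k)$. For the differences put $\varrho_j=\sup_\lambda\mathrm{dist}(\nu_j-c,\mathbb Z)$. Applying (11) on a grid in $\lambda$ with spacing of order $d$ shows that at most $Cd^{-65}$ indices have $\varrho_j>d$. Take $\delta_k\le d_2\le d_1$ and distinguish three cases.

- If $\varrho_i,\varrho_j\le d_1$, a violation puts $k\omega$ within $3d_1$ of an integer.
- If $\varrho_i>d_1$ and $\varrho_j\le d_2$, it puts $k\omega-\nu_i+c$ within $2d_2$ of an integer. The case with $i$ and $j$ interchanged is similar.
- In all remaining pairs both $\varrho_i$ and $\varrho_j$ exceed $d_2$.

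The excluded measure is therefore at most

$$C\,(d_1+d_1^{-65}d_2+d_2^{-130}\delta_k).\tag{16}$$

With $\tau=2(130\cdot66+1)$, $d_1=\delta_k^{2/\tau}$ and $d_2=d_1^{66}$, this is $C\gamma^{2/\tau}k^{-2}$. We sum over $k$ and over the steps, and impose (14) on the limiting $\omega$ and $A$ as well. The total is $O(\gamma^{2/\tau})$, which is as small as we wish. From now on $\lambda$ is a retained value.

Four more canonical transformations remove, in order of degree, the terms $yz$, the $\theta$-dependent terms $y^2$, the terms $y^2z$ and the $\theta$-dependent terms $y^3$. They involve only the divisors $k\omega$ and $k\omega\pm A$. They are $O(\epsilon)$, and their differentials at $y=z=0$ differ from the identity by finite rank. In the original units we obtain a canonical chart $\phi=\Phi(\alpha,\theta,y,z)$ in which

$$\mathcal E=e(y)+\langle z,Az\rangle+O(|y|^4+|y|^3\|z\|+|y|\|z\|^2+\|z\|^3),$$

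$$e(y)=e(0)+\mu y_0+\omega y_1+\tfrac12\sum_{a,a'=0,1}\chi_{aa'}y_ay_{a'}+\text{cubic terms},\qquad\chi\equiv\chi_{11},\quad\kappa\equiv\partial_{y_1}^3e .\tag{17}$$

For a scalar $y$, the loop $\varphi_y(\theta)=\Phi(0,\theta,(0,y),0)$ has norm 1 and action $I=\epsilon^2+y$. Up to $O(y^3)$ it solves the MF equation with frequencies $(\mu_y,\omega_y)=\nabla e(0,y)$. At $y=0$ it is the exact solution (2), and it is analytic in $\theta$.

To evaluate $\chi$, note that on this loop $v=\sqrt I\,v_1+O(\epsilon^2)$ and $\omega_y=\omega_0+O(\epsilon)$. These estimates, and the next two, hold for the Taylor coefficients through second order in $y/\epsilon^2$. The equation $(i\omega_y\partial_\theta-\Omega)v=\delta G/\delta v^*$ fixes the harmonics $k=0,\pm2$ of $v$ as $I(k\omega_0-\Omega)^{-1}g_k+O(\epsilon^3)$. Its projection on $v_1$ then gives $\omega_y=\omega_0+\chi_0I+O(\epsilon^3)$. Consequently

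$$\omega=\omega_0+\chi_0\epsilon^2+O(\epsilon^3),\qquad\chi=\chi_0+O(\epsilon)\ne0,\qquad\kappa\epsilon^2=O(\epsilon).\tag{18}$$

We also need an exact expression for $\kappa$. The average of $\mathcal E(\phi)-\mu(\|\phi\|^2-1)-\omega(\mathrm{Re}\langle\phi,i\phi'\rangle-I)$, as a functional of the loop $\phi$ and of $\mu,\omega$, is stationary up to $O(y^3)$ at $(\varphi_y,\mu_y,\omega_y)$. Replacing these three arguments by their linear approximations in $y$ changes its value by $O(y^4)$. Comparing the coefficients of $y^3$ gives

$$\frac\kappa6=\overline{\mathcal E_3(Y)-\chi_{01}\|Y\|^2-\chi_{11}\mathrm{Re}\langle Y,iY'\rangle},\tag{19}$$

where $Y=\partial_y\varphi_y|_{y=0}$ and $\mathcal E_3$ is the cubic Taylor term of $\mathcal E$ at $\varphi(\theta)$.

We turn to the quantum problem, keeping $\epsilon$ fixed and setting $\eta=N^{-1/2}$. Let $H$ be the second quantized form of (1) and $\hat N$ the number operator. Let $P_N$ project on $\hat N=N$, and let $\mathcal D(u)=e^{\hat a^\dagger(u)-\hat a(u)}$.

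The differential $S(\theta)$ of $\Phi$ at $(0,\theta,0,0)$ is a symplectic map from the deviations $(q_0,q_1,p_0,p_1,z)$ of $(\alpha,\theta,y_0,y_1,z)$ to $\delta\phi$. By construction its antilinear part is HS. Such a map is implemented by a unitary $U(\theta)$, unique up to a phase [19]. This unitary preserves the domains of all powers of $\hat N$, and it can be chosen smooth and periodic in $\theta$ on their intersection. We represent its argument as a function of $p=(p_0,p_1)$ with values in the Fock space over $\mathfrak k$, whose vacuum is $|0\rangle$.

By Eq. (17), $S$ reduces the linearized MF flow to that of $\frac12\sum\chi_{aa'}p_ap_{a'}+\langle z,Az\rangle$. Each quadratic quantum evolution implements its classical flow [8,19], so $U$ reduces the Bogoliubov evolution in the same way, up to a phase. Vacuum matrix elements show that the rate of this phase is smooth in $\theta$. A periodic change of the phase of $U$ makes it a constant $c_0$.

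Put $T(\theta)=e^{iN\vartheta(\theta)}\mathcal D(\sqrt N\varphi(\theta))U(\theta)$, where $\vartheta'=\mathrm{Re}\langle\varphi,i\varphi'\rangle-\epsilon^2$. Since $\Phi$ is canonical, $p_0=2\mathrm{Re}\langle\varphi,\delta\phi\rangle$ and $p_1=2\mathrm{Re}\langle i\varphi',\delta\phi\rangle$. On periodic vector functions of $\theta$ we therefore have the exact identities

$$T^\dagger\hat NT=N+\sqrt N\,p_0+Q_0,\qquad T^\dagger i\partial_\theta T=N\epsilon^2+\sqrt N\,p_1+Q_1,\tag{20}$$

with $Q_0=U^\dagger\hat NU$ and $Q_1=i\partial_\theta+iU^\dagger U'$, and

$$T^\dagger(H-\mu\hat N-i\omega\partial_\theta)T=N[e(0)-\mu-\omega\epsilon^2]+c_0+\mathbb K,$$

$$\mathbb K=\mathbb L+\tfrac12\sum\chi_{aa'}p_ap_{a'}+\eta V_3+\eta^2V_4,\qquad\mathbb L=-i\omega\partial_\theta+\sum_j\nu_j\hat n_j .\tag{21}$$

Here $\hat n_j$ counts the quanta in the $j$th eigenmode of $A$. The terms of order $\sqrt N$ cancel by the MF equation. The operators $V_3$ and $V_4$ are the cubic and quartic parts of the displaced interaction, conjugated by $U$. They are independent of $N$ and bounded by powers of $\hat N+1$.

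Define $N$-particle states by

$$J\xi=\sqrt N\,P_N\int_0^{2\pi}\frac{d\theta}{2\pi}\,T(\theta)\xi(\theta),\qquad J_n\xi=J(e^{in\theta}\xi),\qquad x_n=\frac{n-N\epsilon^2}{\sqrt N}.\tag{22}$$

Let $\tilde p=(p_0,p_1-x_n)$. Integration by parts in Eqs. (20) and (21) yields

$$J_n(\tilde p_a+\eta Q_a)\xi=0,\qquad\big[H_N-Ne(0)-c_0-\omega(n-N\epsilon^2)\big]J_n\xi=J_n\mathbb K\xi .\tag{23}$$

The second identity is first obtained weakly, against vectors in the domain of $H_N$, which is legitimate because $h\varphi\in L^2$. It then holds strongly by self-adjointness.

Our initial state is the normalized form of

$$\Psi^f=N^{1/4}P_N\,T(0)\big[e^{-p_0^2/2}f(p_1)|0\rangle\big],\tag{24}$$

where $f$ is a Schwartz function with $\int|f|^2=1$. The choice $f\propto e^{-p_1^2/4\sigma^2}$ is the one meant in Eq. (4). It gives a number-projected squeezed coherent state, with all modes except the breathing mode in their quasiparticle vacuum.

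To compute scalar products, write $P_N=\int e^{-i\alpha(\hat N-N)}d\alpha/2\pi$. This leads to the kernel

$$\Gamma(\theta,\mathbf s)=e^{i\sqrt N\epsilon^2s_1}\,T^\dagger(\theta)\,e^{-i\eta s_0(\hat N-N)}\,T(\theta+\eta s_1),\qquad|s_0|,|s_1|\le\pi/\eta .$$

Place a factor $(\hat N+1)^{-2}$ on each side of it. For fixed $\mathbf s$, Eq. (20) and Duhamel's formula then give $\Gamma\to e^{-i\mathbf s\cdot p}$ in norm, uniformly in $\theta$.

Moreover, $\Gamma$ contains a displacement $\mathcal D(u)$ with $\|u\|\ge C^{-1}|\mathbf s|$, because the torus $e^{-i\alpha}\varphi(\theta)$ is embedded. Applying $[\hat a(u/\|u\|),\mathcal D(u)]=\|u\|\mathcal D(u)$ four times bounds the same norm by $C(1+|\mathbf s|)^{-4}$. By dominated convergence we may replace $\Gamma$ by its limit, and the integral over $\mathbf s$ then sets $\tilde p=0$. For $\xi=\sum\xi_ne^{in\theta}$ and $\zeta=\sum\zeta_ne^{in\theta}$ this gives

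$$\langle J\xi,J\zeta\rangle=\sum_n\big\langle\xi_n(0,x_n),\zeta_n(0,x_n)\big\rangle+o(1)\|\xi\|_*\|\zeta\|_*,\qquad\|J\xi\|\le C\|\xi\|_* .\tag{25}$$

Here $\|\xi\|_*^2=\overline{\|(\hat N+1)^2\xi\|^2}$, and the $o(1)$ does not depend on $\xi$ or $\zeta$. Put $\xi^{(0)}=e^{-\tilde p^2/2}|0\rangle$. The same kernel gives, for a fixed vector $\zeta$ and uniformly for bounded $x_n$,

$$\|N^{1/4}P_NT(0)\zeta\|\to\big\|\zeta|_{p_0=0}\big\|,\qquad\langle J_n\xi^{(0)},\Psi^f\rangle=N^{-1/4}[f(x_n)+o(1)].\tag{26}$$

We now correct $J_n\xi^{(0)}$ to an accurate eigenstate. Treat $x=x_n$ as a parameter. Consider polynomials in $x$ and $\tilde p$, multiplied by $e^{-\tilde p^2/2}$, whose coefficients are smooth in $\theta$ and contain finitely many quanta. This class is preserved by $V_3$, $V_4$ and $Q_a$. We seek in it $\xi=\sum_{j=0}^2\eta^j\xi^{(j)}$ and $\zeta_a=\sum_{j=0}^2\eta^j\zeta_a^{(j)}$ such that

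$$\big(\mathbb K-\tfrac12\chi x^2-\eta e_1-\eta^2e_2\big)\xi=\sum_a(\tilde p_a+\eta Q_a)\zeta_a+O(\eta^3).\tag{27}$$

By Eq. (23), $J_n$ annihilates the sum on the right.

We have $\frac12\sum\chi_{aa'}p_ap_{a'}-\frac12\chi x^2=\sum\tilde p_al_a$, where $l_a=\chi_{a1}x+\frac12\sum_{a'}\chi_{aa'}\tilde p_{a'}$. Order zero is thus solved by $\zeta_a^{(0)}=l_a\xi^{(0)}$. The sources at the next two orders are

$$F_1=V_3\xi^{(0)}-\sum_aQ_a\zeta_a^{(0)},\qquad F_2=(V_3-e_1)\xi^{(1)}+V_4\xi^{(0)}-\sum_aQ_a\zeta_a^{(1)} .\tag{28}$$

With $F_j^0=F_j|_{\tilde p=0}$, these orders are solved by

$$e_j=\overline{\langle0|F_j^0\rangle},\qquad\xi^{(j)}=e^{-\tilde p^2/2}\,\mathbb L^{-1}\big(e_j|0\rangle-F_j^0\big),\qquad\sum_a\tilde p_a\big(\zeta_a^{(j)}-l_a\xi^{(j)}\big)=F_j-e^{-\tilde p^2/2}F_j^0 .\tag{29}$$

The last equation is solvable by polynomial division, since its right side vanishes at $\tilde p=0$. The source $F_j$ contains at most $3j\le6$ quanta of the modes $\nu$. By (14), $\mathbb L^{-1}$ costs at most a factor $C(1+|k|)^\tau$ on its $k$th harmonic, and so preserves smoothness in $\theta$.

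The source $F_1$ is obtained from $\xi^{(0)}$ by an odd polynomial of degree three in $x$ and the fluctuation operators. Hence $e_1$ is odd in $x$ and at most cubic. Shifting $p_1$ by $x$ displaces the field by $xY$. The leading terms of $V_3$, $Q_0$ and $Q_1$ in $x$ are therefore $x^3\mathcal E_3(Y)$, $x^2\|Y\|^2$ and $x^2\mathrm{Re}\langle Y,iY'\rangle$. Comparison with Eq. (19) gives

$$e_1(x)=\overline{\langle0|F_1^0\rangle}=\tfrac16\kappa x^3+\beta x,\tag{30}$$

which defines $\beta$. For bounded $x_n$, the state $J_n\xi$ has norm $1+o(1)$ and solves the eigenvalue equation of $H_N$ up to $O(\eta^3)$, with

$$E_n=Ne(0)+c_0+\omega(n-N\epsilon^2)+\tfrac12\chi x_n^2+\eta e_1(x_n)+\eta^2e_2(x_n).\tag{31}$$

Self-adjointness gives $\mathrm{Im}\,E_n=O(\eta^3)$, so the polynomials $e_1$ and $e_2$ are real.

Let the coefficients $c_n$ be supported on $|x_n|\le L$, with $\sum|c_n|^2$ bounded. For any $\zeta$ in our class, expansion of $\zeta$ in harmonics shows that $\|\sum c_ne^{in\theta}\zeta(x_n,\theta)\|_*\le C_L$. By Eq. (25) the errors of the individual states do not accumulate, and Duhamel's formula gives

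$$e^{-iH_Nt}\sum_nc_nJ_n\xi^{(0)}=\sum_nc_ne^{-iE_nt}J_n\xi^{(0)}+O(\eta+|t|\eta^3).\tag{32}$$

Take $c_n=N^{-1/4}f(x_n)$ for $|x_n|\le L$. By Eqs. (25) and (26), $\|\Psi^f\|\to1$, and the squared distance between $\Psi^f$ and this packet tends to $\int_{|x|>L}|f|^2$. That distance is conserved in time, so we may let $L\to\infty$ after $N\to\infty$.

Let $\hat O$ be the average of a bounded $r$-particle operator $O$ over the particles. In second quantized form it commutes with $P_N$. On our class,

$$T^\dagger\hat OT=\langle\varphi^{\otimes r},O\varphi^{\otimes r}\rangle+O(\eta\|O\|).$$

Since $\sum_k\|\rho_k^{(r)}\|_1<\infty$, Eqs. (25) and (32) now yield Eq. (3) with $m_k$ replaced by $\sum_nc_n^*c_{n+k}e^{-i(E_{n+k}-E_n)t}$.

The term $e_2$ contributes only $O(\eta^3)$ to this energy difference. Up to $o(1)$ we may therefore take

$$m_k(t)=\eta\sum_n|f(x)|^2\exp\Big\{-ikt\big[\omega+\eta\chi x+\eta^2(\tfrac12\kappa x^2+\beta)\big]\Big\}\Big|_{x=x_n+\eta k/2}.\tag{33}$$

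This holds for every Schwartz profile $f$. For a Gaussian, Poisson summation turns it into Eq. (4), and the proof is complete.

Equation (3) also determines the mean square radius, the quantity plotted in Ref. [3]. Equations (20), (21) and (26) give $\langle H_N\rangle/N\to e(0)$. Along any sequence of admissible times, the limit points of (3) are mixtures of points of the orbit, all of energy $e(0)$. The interaction energy converges by the case $r=2$, so the sum of the kinetic and trap energies converges. Each of these is lower semicontinuous, and hence each converges separately.

Let us discuss the solution. For $t=o(\sqrt N)$ we have $m_k=e^{-ik\omega t}+o(1)$, which is the MF motion. On the scale $\sqrt N$ the density matrix becomes mixed, with $|m_k|\simeq e^{-k^2t^2/\tau_c^2}$. This is therefore the exact scale on which MF theory fails. The fundamental harmonic returns at the multiples of $\tau_r$, where

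$$\tau_c=\frac{\sqrt{2N}}{\sigma|\chi|},\qquad\tau_r=\frac{2\pi N}{|\chi|},\qquad\lim_{N\to\infty}|m_1(l\tau_r)|=\Big[1+\Big(\frac{2\pi l\kappa\sigma^2}{\chi}\Big)^2\Big]^{-1/4}.\tag{34}$$

The $k$th harmonic returns at the multiples of $\tau_r/k$. For Poissonian fluctuations, $\sigma=\epsilon$, the times reduce at leading order in $\epsilon$ to those of Ref. [5]. At fixed amplitude the revivals remain incomplete even as $N\to\infty$, unless $\kappa=0$. By Eq. (18), the first ones are nearly complete when $\sigma=\epsilon$ is small.

The first three terms of Eq. (8) are the coefficient $g_1$ of the analytical two-level solution [3], in units of $\lambda/N$. The fourth term comes from the next radial level and is of the same order, because the parabolic spectrum is equidistant. The two-level truncation thus does not become exact at weak coupling. In the limits $\epsilon\to0$, $\lambda\to0$ and $b\to0$, taken in this order, Eq. (9) shows that it underestimates both times in the spherical trap by the factor $1089/128\approx8.5$.

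Finally, consider an uncorrelated initial state, as used in Ref. [3], namely $\varphi(0)^{\otimes N}$, and let $\lambda\le1$. This state is proportional to $P_NT(0)\zeta$, where $\zeta$ is the image of the Fock vacuum under $U^\dagger(0)$. The restriction $\zeta|_{p_0=0}$ is the Gaussian annihilated by the operators $U^\dagger\hat a(u)U$ with $u\perp\varphi(0)$, which do not contain $q_0$.

In the complex coordinates $(p_1/2\epsilon-i\epsilon q_1,z)$, the creation part of these operators has HS norm at most $C\lambda+O(\epsilon)$, with $C$ depending only on $b$. The first term comes from the map $v\mapsto u$, and the second from the nonlinear changes of coordinates. By Eq. (26), the product state is then asymptotically within $C\lambda+O(\epsilon)$ of the Gaussian state $\Psi^f$ with $\sigma=\epsilon$, up to a phase.

Let $\hat N_+$ count the atoms outside $\phi_0$. Positivity of $\hat w$ gives $H_N\ge N\mathcal E(\phi_0)+(\inf D)\hat N_+-\lambda w(0)/2$. Both states therefore keep $\langle\hat N_+\rangle/N\le C\epsilon^2+o(1)$ at all times. For a one-particle observable and any normalized $\Psi$,

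$$\|(\hat O-\langle\phi_0,O\phi_0\rangle)\Psi\|^2\le C\|O\|^2\langle\hat N_++1\rangle/N .$$

By the Cauchy–Schwarz inequality, Eq. (3) with $r=1$ and $\sigma=\epsilon$ holds for the product state with an additional error $\epsilon[C\lambda+O(\epsilon)]$. The oscillation itself is of order $\epsilon$. At weak coupling the uncorrelated condensate thus collapses and revives according to Eq. (4), with a small relative error.

In conclusion, a breathing oscillation with a macroscopic number of quanta collapses and revives under the full many-body evolution, and Eq. (4) describes it through $o(\sqrt N)$ revivals. The derivation requires an interaction range independent of $N$, a small but fixed amplitude, and a coupling outside a set of small measure. It does not cover the zero-range limit taken together with $N\to\infty$, anisotropic traps, or a thermal cloud.

---

[1] D. S. Jin *et al.*, Phys. Rev. Lett. **77**, 420 (1996); M.-O. Mewes *et al.*, *ibid.* **77**, 988 (1996).

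[2] S. Stringari, Phys. Rev. Lett. **77**, 2360 (1996).

[3] A. B. Kuklov, N. Chencinski, A. M. Levine, W. M. Schreiber, and J. L. Birman, arXiv:cond-mat/9611207.

[4] L. P. Pitaevskii, arXiv:cond-mat/9701004.

[5] F. Dalfovo, C. Minniti, and L. P. Pitaevskii, arXiv:cond-mat/9709010.

[6] R. Graham *et al.*, arXiv:cond-mat/9612060.

[7] I. Sh. Averbukh and N. F. Perelman, Phys. Lett. A **139**, 449 (1989); M. Combescure and D. Robert, arXiv:quant-ph/0510151.

[8] K. Hepp, Commun. Math. Phys. **35**, 265 (1974); M. Lewin, P. T. Nam, and B. Schlein, Amer. J. Math. **137**, 1613 (2015).

[9] P. T. Nam, S. Rademacher, and A. Soffer, arXiv:2511.12748.

[10] N. Benedikter, C. Boccato, and U. Morellini, arXiv:2611.23493.

[11] L. Boßmann, S. Petrat, and R. Seiringer, arXiv:2006.09825.

[12] J. Pöschel, Ann. Scuola Norm. Sup. Pisa **23**, 119 (1996); L. H. Eliasson and S. B. Kuksin, Ann. of Math. **172**, 371 (2010).

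[13] B. Grébert and L. Thomann, arXiv:1003.2793; B. Grébert and E. Paturel, arXiv:1603.07455; J. Liu, C. Qi, and G. Shi, arXiv:2407.19312.

[14] V. P. Maslov and O. Yu. Shvedov, arXiv:q-alg/9512012. For quasimodes on stable orbits in finite dimensions, see J. V. Ralston, Commun. Math. Phys. **51**, 219 (1976).

[15] P. Grech and R. Seiringer, arXiv:1205.5259.

[16] T. Kato, *Perturbation Theory for Linear Operators* (Springer, 1976), Theorem VII.3.9: a self-adjoint analytic family with fixed domain and compact resolvent has a complete set of eigenvectors and eigenvalues analytic along the real interval.

[17] H. Koch and D. Tataru, Duke Math. J. **128**, 369 (2005). In three dimensions $\|\Pi_n\|_{L^2\to L^p}\le Cn^{(1/p-1/2)/2}$ for $2\le p<3$.

[18] R. Bhatia, C. Davis, and A. McIntosh, Linear Algebra Appl. **52/53**, 45 (1983).

[19] D. Shale, Trans. Amer. Math. Soc. **103**, 149 (1962); L. Bruneau and J. Dereziński, J. Math. Phys. **48**, 022101 (2007).
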